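\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Res}{\operatorname{Res}}

\title{Holomorphy of the mixed cube $L$-function for $\GL(4)$ via a Speh representation}
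\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Automorphic $L$-functions, Speh representations, intertwining operators, exceptional group $E_8$}

\begin{document}

\begin{abstract}
Let $\sigma$ be a unitary cuspidal automorphic representation of $\GL_4$ over a number field, let $\chi$ be a unitary Hecke character, and let $r$ be the $20$-dimensional representation of $\GL_4(\C)$ of highest weight $(2,1,0,0)$. We prove the holomorphy conjecture of Langlands for the complete $L$-function $L(s,\sigma,r\otimes\chi)$. It is entire, except in one explicit case where it has two simple poles on the boundary of the critical strip. We locate this $L$-function in an intertwining operator on $E_8$ attached to a Speh representation, and control that operator by the Cauchy--Schwarz inequality. As applications, we show that $L(s,\sigma)$ divides $L(s,\sigma^\vee\times\wedge^2\sigma)$, and we bound smoothed sums of the Dirichlet coefficients.
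\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many automorphic $L$-functions are known to be meromorphic only because they are quotients of $L$-functions that are better understood. To prove that such a function is holomorphic, one has to show that every zero of the denominator is a zero of the numerator. The prototype is Dedekind's question on quotients of zeta functions of number fields.

Several cases have been settled, by different methods. Shimura \cite{Shimura} and Gelbart and Jacquet \cite{GJ} treated the symmetric square for $\GL_2$. Kim and Shahidi \cite{KS1} treated the symmetric cube, using cuspidal Eisenstein series on $G_2$. Jiang and Rallis \cite{JR} found the quotient of zeta functions for a cubic extension in a degenerate Eisenstein series on $G_2$. The adjoint $L$-function was studied by Hundley and Zhang \cite{HZ} for $\GL_3$, and Yang \cite{Yang} proved its holomorphy for $\GL_n$ with $n\le 4$.

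Up to duality and twisting, the irreducible representations of $\GL_4(\C)$ of dimension between $2$ and $19$ are the standard representation, the exterior square, the symmetric square and the adjoint representation. This paper concerns one of the next representations, the \emph{mixed cube} $r$ of dimension $20$. It is defined by
\begin{equation}\label{eq-plethysm}
V\otimes\wedge^2V=r\oplus\wedge^3V,\qquad V=\C^4 .
\end{equation}

Let $F$ be a number field with ring of adeles $\A$. Let $\sigma$ be an irreducible unitary cuspidal automorphic representation of $\GL_4(\A)$ with central character $\omega$, and let $\chi$ be a unitary character of $F^\times\backslash\A^\times$. If $\phi_v$ is the Langlands parameter of $\sigma_v$, we put
$$
L(s,\sigma,r\otimes\chi)=\prod_v L(s,(r\circ\phi_v)\otimes\chi_v),
$$
where the product runs over all places. By the theorem of Kim \cite{Kim2}, completed by Henniart \cite{He1}, the representation $\wedge^2\sigma$ of $\GL_6(\A)$ is automorphic. Hence \eqref{eq-plethysm} gives
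\begin{equation}\label{eq-quotient}
L(s,\sigma,r\otimes\chi)=\frac{B(s)}{L(s,\tau)},\qquad
B(s)=L(s,(\sigma\otimes\chi)\times\wedge^2\sigma),\qquad \tau=\sigma^\vee\otimes\omega\chi .
\end{equation}
This yields the meromorphic continuation and the functional equation. It leaves a possible pole at each of the infinitely many zeros of $L(s,\tau)$. The general conjectures of Langlands \cite{La1} predict that none of these poles occurs.

\begin{conjecture}[Langlands]\label{conj}
The function $L(s,\sigma,r\otimes\chi)$ is holomorphic for $0<\re(s)<1$.
\end{conjecture}

\subsection{Statement of main result}

\begin{theorem}\label{thm-main}
Conjecture~\ref{conj} is true for every $F$, $\sigma$ and $\chi$. More precisely:
\begin{enumerate}
\item[(i)] If $(\sigma\otimes\chi)^\vee\otimes|\cdot|^{it}$ is an isobaric summand of $\wedge^2\sigma$ for some $t\in\R$, then $L(s,\sigma,r\otimes\chi)$ has simple poles at $s=-it$ and $s=1-it$, and no other poles.
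\item[(ii)] In all other cases $L(s,\sigma,r\otimes\chi)$ is entire and bounded in vertical strips.
\end{enumerate}
\end{theorem}

In particular, if $\wedge^2\sigma$ is cuspidal, then all the twists are entire.

\begin{remark}
The representation $r$ does not occur in the lists of the Langlands--Shahidi method \cite{La2,Sh4}. To our knowledge, even the finiteness of the set of poles was open for general $\sigma$. For essentially self-dual $\sigma$ the theorem can be deduced from known cases of functoriality, as we do in Proposition~\ref{prop-selfdual}. The new case is that of all other $\sigma$.
\end{remark}

\subsection{Method of proof}

The split group of type $E_8$ has Levi subgroups $M\subset M'$ of types $A_3\times A_3$ and $A_7$. The triple $(\sigma,\sigma,\chi)$ determines a cuspidal representation $\pi$ of $M(\A)$. The long intertwining operator for $\pi$ depends on two complex variables. It has a pole along the line where the Eisenstein series on $M'$ has the Speh representation $\Delta(\sigma,2)$ of Jacquet \cite{Ja} as its residue. Let $\cR(s)$ be the residue of the operator along this line; it is defined in \eqref{eq-R}. The first step is global.

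\begin{theorem}[Theorem~\ref{thm-global} and Lemma~\ref{lem-stabilizer}]
Assume that $\omega$ and $\chi$ are trivial on $\R_{>0}$ and that $\tau\not\cong\tau^\vee$. Then $\cR(s)$ is holomorphic for $\re(s)>-\frac12$.
\end{theorem}

For cuspidal inducing data, the absence of poles in the non-self-dual case goes back to Langlands \cite{La3}, and Kim \cite{Kim1} turned it into a tool for $L$-functions. That result applies in the closed positive chamber, which our line leaves when $\re(s)<1$. We go further by bounding the inner product of two pseudo-Eisenstein series.

The second step is to compute the scalar part of $\cR(s)$. One root contributes $B(s)/B(s+1)$, and another contributes $L(s-1,\tau)/L(s,\tau)$. Because of the shift in the Speh representation, these combine to give the quotient \eqref{eq-quotient}. The third step controls the local operators. Together they give the following statement.

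\begin{theorem}[Propositions~\ref{prop-scalar} and~\ref{prop-local}]
We have
$$
\cR(s)=L(s,\sigma,r\otimes\chi)\,d(s)\bigotimes_v\cN_v(s),
$$
where the meromorphic function $d(s)$ has no zero in $\frac12\le\re(s)<1$, and the normalized local operators $\cN_v(s)$ do not vanish at any point.
\end{theorem}

No temperedness assumption is needed. Speh representations were used earlier as inducing data for the study of $L$-functions, notably in the doubling construction of Cai, Friedberg, Ginzburg and Kaplan \cite{CFGK}. The idea of detecting a quotient of $L$-functions in a degenerate Eisenstein series is that of \cite{JR}.

\subsection{Applications}

The first application shows that a Rankin--Selberg $L$-function for $\GL_4\times\GL_6$ inherits all the zeros of a standard $L$-function.

\begin{corollary}\label{cor-zeros}
For every $\sigma$ and every $s_0$ with $0<\re(s_0)<1$,
$$
\operatorname{ord}_{s=s_0}L(s,\sigma^\vee\times\wedge^2\sigma)\ \ge\ \operatorname{ord}_{s=s_0}L(s,\sigma).
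$$
\end{corollary}

For the second application, write the product of the finite local factors of $L(s,\sigma,r\otimes\chi)$ as a Dirichlet series $\sum_{n\ge1}a_nn^{-s}$.

\begin{corollary}\label{cor-sums}
In case {\rm(ii)} of Theorem~\ref{thm-main}, for all $h\in C_c^\infty(\R_{>0})$ and $C>0$ we have
$$
\sum_n a_nh(n/X)=O(X^{-C})\qquad\text{as }X\to\infty .
$$
\end{corollary}

\subsection{Structure of this paper}

Section~\ref{sec-prelim} describes the groups and states the results that we quote. Section~\ref{sec-global} contains the global argument. The scalar factor is computed in Section~\ref{sec-unram}, and the local operators are treated in Section~\ref{sec-local}. Theorem~\ref{thm-main} and its corollaries are proved in Section~\ref{sec-proofs}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Rankin--Selberg $L$-functions and transfers}\label{subsec-RS}

All $L$-functions are complete unless they carry a superscript $S$. We call an automorphic representation of $\GL_n(\A)$ \emph{unitary isobaric} if it is an isobaric sum of unitary cuspidal representations. We use the following three results.

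\begin{enumerate}
\item[(RS)] Let $\Pi$ and $\Pi'$ be unitary isobaric. Then $L(s,\Pi\times\Pi')$ is meromorphic of finite order and satisfies the usual functional equation. It has no zeros with $\re(s)\ge1$ or $\re(s)\le0$. If $\Pi$ and $\Pi'$ are cuspidal, it is entire unless $\Pi'\cong\Pi^\vee\otimes|\cdot|^{it}$. In that case its only poles are simple poles at $-it$ and $1-it$. A unitary isobaric representation is determined by almost all of its local components. See \cite{JPSS,JS,Sh1,MW1,GS}.

\item[(T)] The following transfers send unitary cuspidal representations to unitary isobaric representations, compatibly with the local Langlands correspondence at every place:
\begin{itemize}
\item $\Sym^2$ and $\Sym^3$ for $\GL_2$ \cite{GJ,KS2};
\item the product $\boxtimes$ for $\GL_2\times\GL_2$ \cite{Ra};
\item $\wedge^2$ for $\GL_4$ \cite{Kim2,He1};
\item quadratic base change and quadratic automorphic induction \cite{AC}.
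\end{itemize}

\item[(D)] If $L^S(s,\sigma,\Sym^2\otimes\eta^{-1})$ has a pole at $s=1$ for a unitary Hecke character $\eta$, then $\sigma$ is a weak transfer from a quasi-split form of $\mathrm{GSpin}_4$ \cite{AS,HS}. Concretely (see \cite{AR}), either $\sigma\cong\pi_1\boxtimes\pi_2$ with $\pi_1,\pi_2$ cuspidal on $\GL_2(\A)$, or $\sigma$ is a weak Asai transfer of a cuspidal representation $\pi_1$ of $\GL_2$ over a quadratic extension of $F$.
\end{enumerate}

Twisting $\sigma$ or $\chi$ by $|\cdot|^{it}$ only translates $s$ vertically. We therefore assume from now on that $\omega$ and $\chi$ are trivial on $\R_{>0}\subset\A^\times$.

\subsection{The groups}

Let $G$ be the split group of type $E_8$ over $F$. We realize its cocharacter lattice as
$$
\Big\{(a;b)\in\Z^8\times\Z:\ \sum_i a_i=3b\Big\},\qquad\text{with quadratic form }\sum_i a_i^2-b^2 .
$$
Put $\mathbf 1=e_1+\dots+e_8$. The $120$ positive coroots are
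\begin{equation}\label{eq-coroots}
(e_i-e_j;0),\qquad (e_i+e_j+e_k;1),\qquad(\mathbf 1-e_i-e_j;2),\qquad(\mathbf 1+e_i;3),
\end{equation}
where $i<j<k$. The coroots with $b=0$ are those of a standard Levi subgroup $M'$. Comparing root data, we identify $M'$ and a smaller standard Levi subgroup $M$ as follows:
\begin{align*}
M'&=\{(g,t)\in\GL_8\times\GL_1:\ \det g=t^3\},\\
M&=\{(g_1,g_2,t)\in\GL_4\times\GL_4\times\GL_1:\ \det g_1\det g_2=t^3\}.
\end{align*}
Let $P=MN$ be the standard parabolic subgroup with Levi subgroup $M$, and let $A_M$ be the split center of $M$.

We write $\lambda=(u,z)\in\mathfrak a_{M,\C}^*$ for the character $|\det g_1|^{z/3+u/2}|\det g_2|^{z/3-u/2}$. Its pairing with the coroot $(a;b)$ is
$$
bz+\tfrac12(p-q)u,\qquad p=a_1+\dots+a_4,\quad q=a_5+\dots+a_8 .
$$
By \eqref{eq-coroots}, the $108$ positive coroots outside $M$ give the following linear forms.
\begin{equation}\label{eq-forms}
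\begin{array}{c|cccccc}
\text{linear form}&u&z\pm\frac32u&z\pm\frac12u&2z\pm u&2z&3z\pm\frac12u\\ \hline
\text{multiplicity}&16&4&24&6&16&4
\end{array}
\end{equation}

The group $W(M)=N_G(M)/M$ acts faithfully on $\mathfrak a_M^*$. It permutes these forms up to sign and respects their multiplicities. It therefore acts by signed permutations on the pair $z+\frac12u$, $z-\frac12u$. Thus $W(M)$ embeds in the dihedral group of order $8$. We need three of its elements:
$$
w_\beta(u,z)=(-u,z),\qquad w_0(u,z)=(-u,-z),\qquad w_1=w_0w_\beta .
$$
Here $w_\beta\in M'$ exchanges the two blocks, and $w_0$ is the class of the long element $-1$ of the Weyl group of $G$. The positive roots of $A_M$ made negative by $w_1$ are all those outside $M'$.

Restrict the automorphic forms in $\sigma\otimes\sigma\otimes\chi$ to $M(\A)$. This gives a space of cusp forms on which the Whittaker functional is non-zero. We fix a globally generic irreducible summand $\pi$ of this space. It is trivial on $A_M(\R_{>0})$. Each $\pi_v$ is a direct summand of the restriction of $\sigma_v\otimes\sigma_v\otimes\chi_v$ to $M(F_v)$, and this restriction is a finite direct sum of irreducible representations. Put
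$$
W_\pi=\{w\in W(M):\ w\pi_v\cong\pi_v\text{ for almost all }v\}.
$$
Comparing Satake parameters, we see that $w_\beta\in W_\pi$.

\subsection{Intertwining operators and pseudo-Eisenstein series}

Fix a maximal compact subgroup $\mathbf K$ of $G(\A)$ in good position. Let $\cA$ be the space of $\mathbf K$-finite cuspidal automorphic forms on $A_M(\R_{>0})N(\A)M(F)\backslash G(\A)$, with its usual inner product. Let $\cA(\pi)$ be the part that comes from cuspidal representations isomorphic to $\pi$ at almost all places. It contains the space $I(\pi)$ induced from the space of $\pi$.

For $w\in W(M)$, let
$$
A(w,\lambda):\cA(\pi)\to\cA(w\pi)
$$
be the standard intertwining operator. The spaces $\cA(w\pi)$ and $\cA(w'\pi)$ are orthogonal unless $w\in w'W_\pi$. Statements on the holomorphy of operators always refer to fixed finite-dimensional spaces of $\mathbf K$-finite vectors.

A Paley--Wiener function $\Phi$ on $\mathfrak a_{M,\C}^*$ and a vector $f\in\cA$ define a pseudo-Eisenstein series $\theta(\Phi,f)\in L^2(G(F)\backslash G(\A))$. We use two results of Langlands \cite{La3}; see \cite[II.2.1, IV.3 and IV.4]{MW2}.

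\begin{enumerate}
\item[(E1)] For $\lambda_0$ deep in the positive chamber,
$$
\langle\theta(\Phi,f),\theta(\Psi,f')\rangle=\int_{\re\lambda=\lambda_0}\ \sum_{w\in W(M)}\Phi(\lambda)\,\overline{\Psi(-w\bar\lambda)}\,\langle A(w,\lambda)f,f'\rangle\,d\lambda .
$$

\item[(E2)] The operator $A(w,\lambda)$ on $\cA(\pi)$ is a composite of rank one operators, one for each indivisible positive root $\gamma$ of $A_M$ with $w\gamma<0$. The factor for $\gamma$ is a meromorphic function of $x=\langle\lambda,\gamma^\vee\rangle$. In $\re(x)\ge0$ it has only finitely many poles, and they are simple, real and positive. Away from these poles it is bounded on every strip $0\le\re(x)\le c$. It has no pole in $\re(x)\ge0$ unless some non-trivial element of $W_\pi$ fixes the line $\langle\lambda,\gamma^\vee\rangle=0$ pointwise.
\end{enumerate}

The operator $A(w_\beta,\lambda)$ depends only on $u$, and we denote it by $A_\beta(u)$. We have
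\begin{equation}\label{eq-cocycle}
A(w_0,(u,z))=A(w_1,(-u,z))\,A_\beta(u).
\end{equation}
Put $\lambda_s=(1,s+\frac12)$. Our main object is the operator
\begin{equation}\label{eq-R}
\cR(s)=\Res_{u=1}A\big(w_0,(u,s+\tfrac12)\big)=A(w_1,w_\beta\lambda_s)\circ\Res_{u=1}A_\beta(u)
\end{equation}
on $I(\pi)$. It is meromorphic in $s$, because no form in \eqref{eq-forms} other than $u$ is constant on the line $u=-1$.

\section{The global computation}\label{sec-global}

In this section we prove the holomorphy of $\cR(s)$.

\begin{theorem}\label{thm-global}
If $W_\pi=\{1,w_\beta\}$, then $\cR(s)$ is holomorphic for $\re(s)>-\frac12$.
\end{theorem}

The proof takes up the rest of the section. Fix $f\in I(\pi)$ and $f'\in\cA(w_0\pi)$. Fix Paley--Wiener functions $\Phi$ and $\Psi$. We require $\Phi(u,z)$ to vanish whenever $u$ is a pole of $A_\beta$ in $\re(u)\ge0$ other than $u=1$.

For $t\in\R$, the function $\Phi_t(u,z)=e^{tz}\Phi(u,z)$ is again a Paley--Wiener function. Set
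$$
\mathcal I(t)=\langle\theta(\Phi_t,f),\theta(\Psi,f')\rangle .
$$

\subsection{Boundedness of the inner product}

We compute $\|\theta(\Phi_t,f)\|^2$ by (E1). By orthogonality only $w=1$ and $w=w_\beta$ contribute. For both of them the $z$-coordinate of $-w\bar\lambda$ is $-\bar z$. Hence
$$
\Phi_t(\lambda)\overline{\Phi_t(-w\bar\lambda)}=e^{tz}e^{-tz}\,\Phi(\lambda)\overline{\Phi(-w\bar\lambda)} .
$$
The norm of $\theta(\Phi_t,f)$ is therefore independent of $t$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq-bounded}
\sup_{t\in\R}|\mathcal I(t)|<\infty .
\end{equation}

\subsection{Moving the contour}

We now apply (E1) to $\mathcal I(t)$. Only the elements of $w_0W_\pi=\{w_0,w_1\}$ contribute. Write $\lambda_0=(u_0,c)$, with $u_0>1$ and $c>\frac32u_0$. Up to a non-zero constant that depends on the measure,
$$
\mathcal I(t)=\int_{\re z=c}\int_{\re u=u_0}e^{tz}H(u,z)\,du\,dz,
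$$
where
$$
H(\lambda)=\Phi(\lambda)\Big(\overline{\Psi(\bar\lambda)}\,\langle A(w_0,\lambda)f,f'\rangle+\overline{\Psi(w_\beta\bar\lambda)}\,\langle A(w_1,\lambda)f,f'\rangle\Big).
$$

Consider the tube
$$
\mathcal T=\{(u,z):\ \re(z)\ge\tfrac32|\re(u)|\}.
$$
It is stable under $w_\beta$, and every form in \eqref{eq-forms} other than $u$ has non-negative real part on it. The only non-trivial element of $W_\pi$ is $w_\beta$, whose fixed line is $u=0$. So by (E2), the operator $A(w_1,\lambda)$ is holomorphic on $\mathcal T$, and it is bounded there as long as $\re\lambda$ stays bounded.

By \eqref{eq-cocycle} and the choice of $\Phi$, the function $(u-1)H(u,z)$ is then holomorphic on $\mathcal T\cap\{\re(u)\ge0\}$. It decreases rapidly in the imaginary directions.

We first move the $u$-contour to $\re(u)=0$, crossing the pole at $u=1$. In the remaining double integral we then move the $z$-contour to $\re(z)=0$. This gives
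$$
\mathcal I(t)=\int_{\re z=0}\int_{\re u=0}e^{tz}H(u,z)\,du\,dz+2\pi i\int_{\re z=c}e^{tz}a(z)\,dz,
$$
where
\begin{equation}\label{eq-a}
a(z)=\Res_{u=1}H(u,z)=\Phi(1,z)\,\overline{\Psi(1,\bar z)}\,\big\langle\cR(z-\tfrac12)f,f'\big\rangle .
\end{equation}
The double integral is bounded in $t$, since $|e^{tz}|=1$ on its contour. By \eqref{eq-bounded}, the function
$$
b(t)=\frac1{2\pi i}\int_{\re z=c}e^{tz}a(z)\,dz
$$
is bounded on $\R$.

\subsection{Completion of the proof}

The meromorphic function $a(z)$ is holomorphic for $\re(z)\ge\frac32$, and it decreases rapidly in vertical strips there. Moving the contour to the right, we find that $b(t)=O(e^{c't})$ for every $c'\ge c$.

Thus $b(t)$ is bounded as $t\to+\infty$, and it decays faster than any exponential as $t\to-\infty$. The integral
$$
\int_\R b(t)e^{-tz}\,dt
$$
therefore converges for $\re(z)>0$ and is holomorphic there. By Fourier inversion it equals $a(z)$ on the line $\re(z)=c$. Hence $a(z)$ is holomorphic for $\re(z)>0$.

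Given $z_0$ with $\re(z_0)>0$, we can choose $\Phi$ and $\Psi$ as above with $\Phi(1,z_0)\Psi(1,\bar z_0)\ne0$. By \eqref{eq-a}, the function $\langle\cR(s)f,f'\rangle$ is holomorphic at $s=z_0-\frac12$. Since $f$ and $f'$ were arbitrary, Theorem~\ref{thm-global} follows. \qed

\section{The unramified computation}\label{sec-unram}

In this section we determine the $L$-functions that occur in $A(w_0,\lambda)$.

\subsection{The adjoint action}

The dual group $\widehat M$ is a quotient of $\GL(V_1)\times\GL(V_2)\times\C^\times$, where $V_1=V_2=\C^4$. By \eqref{eq-coroots}, it acts on the Lie algebra of $\widehat N$ as the sum of $V_1\otimes V_2^\vee$ and
$$
\wedge^3(V_1\oplus V_2)\otimes t,\qquad\wedge^6(V_1\oplus V_2)\otimes t^2,\qquad(V_1\oplus V_2)\otimes\det V_1\otimes\det V_2\otimes t^3 .
$$
Here $t$ is the standard character of $\C^\times$. Put
$$
\tau_2=\wedge^2\sigma\otimes\omega\chi^2,\qquad\tau_3=\sigma\otimes\omega^2\chi^3,
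$$
and note that $\tau=\wedge^3\sigma\otimes\chi$. We decompose the exterior powers and evaluate at the Satake parameters of $\pi$. For each linear form $\ell$ in \eqref{eq-forms} this gives an $L$-function $L_\ell(x)$, as follows.
\begin{equation}\label{eq-table}
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
(p,q;b)&\ell&L_\ell(x)&\ell(\lambda_s)\\ \hline
(1,-1;0)&u&L(x,\sigma\times\sigma^\vee)&1\\
(0,3;1)&z-\frac32u&L(x,\tau)&s-1\\
(1,2;1)&z-\frac12u&B(x)&s\\
(2,1;1)&z+\frac12u&B(x)&s+1\\
(3,0;1)&z+\frac32u&L(x,\tau)&s+2\\
(2,4;2)&2z-u&L(x,\tau_2)&2s\\
(3,3;2)&2z&L(x,\tau\times\tau)&2s+1\\
(4,2;2)&2z+u&L(x,\tau_2)&2s+2\\
(4,5;3)&3z-\frac12u&L(x,\tau_3)&3s+1\\
(5,4;3)&3z+\frac12u&L(x,\tau_3)&3s+2
\end{array}
\end{equation}

\begin{lemma}\label{lem-stabilizer}
If $\tau\not\cong\tau^\vee$, then $W_\pi=\{1,w_\beta\}$.
\end{lemma}

\begin{proof}
Otherwise $W_\pi$ is a subgroup of order at least $4$ of the dihedral group of order $8$. Every such subgroup contains the center, so $w_0\in W_\pi$. Then for almost all $v$ the Satake parameter of $\pi_v$ is conjugate in $\widehat M$ to its inverse. Applying the representation in the second row of \eqref{eq-table}, we get $\tau_v\cong\tau_v^\vee$ for almost all $v$. Hence $\tau\cong\tau^\vee$, a contradiction.
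\end{proof}

\subsection{The scalar factor}

Shahidi \cite{Sh3,Sh4} attaches local factors to $\pi_v$ and each row of \eqref{eq-table}, at every place $v$. They are the local factors of the $L$-functions in the table. Indeed, the rank one Levi subgroups involved have type $A_7$ or $A_4\times A_3$, except for the rows $z\pm\frac12u$ and $2z\pm u$, where the type is $D_7$. For type $A$ the equality is proved in \cite{Sh2}. For the rows $z\pm\frac12u$ it is part of Kim's strong lifting theorem \cite[Theorem 5.3.1]{Kim2}, together with \cite{He1}. For the rows $2z\pm u$ see \cite{Kim2,He2}. The archimedean case is \cite{Sh3}.

Let $A_v(w_0,\lambda)$ be the local intertwining operator. We normalize it by
$$
N_v(w_0,\lambda)=\prod_\ell\frac{L_{\ell,v}(\ell(\lambda)+1)}{L_{\ell,v}(\ell(\lambda))}\cdot A_v(w_0,\lambda).
$$
We leave out the $\varepsilon$-factors, as they have no zeros or poles. By the Gindikin--Karpelevich formula \cite{La2}, for almost all $v$ this operator takes the normalized spherical vector to the normalized spherical vector. On $I(\pi)$ we therefore have
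\begin{equation}\label{eq-factor}
A(w_0,\lambda)=\prod_\ell\frac{L_\ell(\ell(\lambda))}{L_\ell(\ell(\lambda)+1)}\cdot\bigotimes_vN_v(w_0,\lambda).
\end{equation}
Proposition~\ref{prop-local} below, whose proof is purely local, shows that $N_v(w_0,\lambda)$ is holomorphic at the generic point of the line $u=1$. We put $\cN_v(s)=N_v(w_0,\lambda_s)$.

\begin{proposition}\label{prop-scalar}
We have
$$
\cR(s)=L(s,\sigma,r\otimes\chi)\,d(s)\bigotimes_v\cN_v(s),
$$
where $d(s)$ is meromorphic and has no zero in $\frac12\le\re(s)<1$.
\end{proposition}

\begin{proof}
Take the residue of \eqref{eq-factor} at $u=1$. The first row of \eqref{eq-table} contributes the constant
$$
\kappa=\frac{\Res_{u=1}L(u,\sigma\times\sigma^\vee)}{L(2,\sigma\times\sigma^\vee)}\ne0 .
$$
The four rows with $b=1$ contribute
$$
\frac{L(s-1,\tau)}{L(s,\tau)}\cdot\frac{B(s)}{B(s+1)}\cdot\frac{B(s+1)}{B(s+2)}\cdot\frac{L(s+2,\tau)}{L(s+3,\tau)} .
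$$
By \eqref{eq-quotient}, the stated identity holds with
$$
d(s)=\kappa\,\frac{L(s-1,\tau)L(s+2,\tau)}{B(s+2)L(s+3,\tau)}\cdot
\frac{L(2s,\tau_2)L(2s+1,\tau\times\tau)L(2s+2,\tau_2)}{L(2s+1,\tau_2)L(2s+2,\tau\times\tau)L(2s+3,\tau_2)}\cdot
\frac{L(3s+1,\tau_3)}{L(3s+3,\tau_3)} .
$$

Let $\frac12\le\re(s)<1$. Every argument in the denominator has real part at least $2$, so the denominator is finite. In the numerator $\re(s-1)<0$, and all the other arguments have real part at least $1$. By (RS), no factor of the numerator vanishes.
\end{proof}

\section{Non-vanishing at the ramified and archimedean places}\label{sec-local}

Let $v$ be any place of $F$. We say that a meromorphic family of operators \emph{vanishes} at $s_0$ if all its matrix coefficients are holomorphic and zero at $s_0$.

\begin{proposition}\label{prop-local}
The operator $N_v(w_0,\lambda)$ is holomorphic at the generic point of the line $u=1$. Its restriction $\cN_v(s)$ to this line does not vanish at any $s_0\in\C$.
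\end{proposition}

\begin{proof}
We adapt an argument of Zhang \cite{Zhang}.

\emph{Reduction to tempered data.} Since $\sigma_v$ is unitary and generic, it is irreducibly induced from a representation
$$
\delta_1|\det|^{e_1}\otimes\dots\otimes\delta_m|\det|^{e_m},\qquad\tfrac12>e_1>\dots>e_m>-\tfrac12,
$$
with each $\delta_i$ tempered. Let $M_0\subset M$ be the corresponding standard Levi subgroup. Let $e\in\mathfrak a_{M_0}^*$ be the exponent given by the $e_i$ on both blocks.

The tempered data restrict to a finite sum of irreducible tempered representations $\delta$ of $M_0(F_v)$. For each $\delta$, the representation of $M(F_v)$ induced from $\delta$ and $e$ is a standard module. It is also semisimple, being a summand of the restriction of $\sigma_v\otimes\sigma_v\otimes\chi_v$. Hence it is irreducible. So $\pi_v$ is one of these standard modules, and the corresponding $\delta$ is generic.

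\emph{Operators for tempered data.} Let $Q$ and $Q'$ be parabolic subgroups of $G$ with Levi subgroup $M_0$. Let
$$
N_{Q'|Q}(\nu):\Ind_Q^G(\delta,\nu)\to\Ind_{Q'}^G(\delta,\nu),\qquad\nu\in\mathfrak a_{M_0,\C}^*,
$$
be the standard intertwining operator, normalized by Shahidi's $L$-factors as above. It is a composite of rank one operators, indexed by the indivisible roots $\gamma$ that are positive for $Q$ and negative for $Q'$. It has the following properties.
\begin{enumerate}
\item[(a)] $N_{Q''|Q'}(\nu)N_{Q'|Q}(\nu)=N_{Q''|Q}(\nu)$ for all $Q,Q',Q''$, up to an entire scalar function without zeros.
\item[(b)] The rank one operator for $\gamma$ is holomorphic when $\re\langle\nu,\gamma^\vee\rangle\ge0$. It is invertible when $\re\langle\nu,\gamma^\vee\rangle=0$.
\item[(c)] If $\re\nu$ lies in the closed positive chamber of $Q$, then $N_{\bar Q|Q}(\nu)\neq0$.
\end{enumerate}
Property (a), and property (b) on the unitary axis, are \cite[Theorem 7.9]{Sh4}; for archimedean $v$ see \cite{Ar,Sh3}. The scalar function in (a) comes from the omitted $\varepsilon$-factors. When $\re\langle\nu,\gamma^\vee\rangle>0$, the intertwining integral converges. Its normalizing factor is then finite and non-zero, because the $L$-factors of a generic tempered representation are holomorphic in the open right half plane \cite{HO}. This proves (b).

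For (c), factor $N_{\bar Q|Q}(\nu)$ into two operators. The first lies inside the Levi subgroup that centralizes $\re\nu$, and it is invertible by (b). The second is a non-zero multiple of a convergent intertwining integral, so it is non-zero.

\emph{Conclusion.} Now let $Q\subset P$ be the standard parabolic subgroup with Levi subgroup $M_0$, and let $Q'=(Q\cap M)\bar N$. The local factors of $\pi_v$ are defined from those of $\delta$ by analytic continuation and multiplicativity. Hence $N_v(w_0,\lambda)$ is $N_{Q'|Q}(e+\lambda)$, followed by translation by $w_0$.

Put $\nu_s=e+\lambda_s$. Among the roots $\gamma$ that occur in $N_{Q'|Q}$, the function $\langle\nu_s,\gamma^\vee\rangle$ is constant only for those in $M'$. For these roots it is a positive multiple of some $1+e_i-e_j$, which is positive. By (b), this proves the first assertion.

Fix $s_0$, and choose $Q^+$ with Levi subgroup $M_0$ whose closed positive chamber contains $\re\nu_{s_0}$. By (a), up to a scalar function without zeros or poles,
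$$
N_{\bar Q^+|Q^+}(\nu_s)=N_{\bar Q^+|Q'}(\nu_s)\,N_{Q'|Q}(\nu_s)\,N_{Q|Q^+}(\nu_s).
$$
Every root that occurs in the first or the third factor on the right is positive for $Q^+$. By (b), these two factors are holomorphic at $s_0$. If the middle factor vanished at $s_0$, the left side would vanish there too. This contradicts (c).
\end{proof}

\section{Proofs of the main results}\label{sec-proofs}

\subsection{Proof of Theorem~\ref{thm-main}}

We prove Conjecture~\ref{conj} in two cases, which together cover all pairs $(\sigma,\chi)$.

\begin{proposition}\label{prop-general}
If $\tau\not\cong\tau^\vee$, then $L(s,\sigma,r\otimes\chi)$ is holomorphic for $0<\re(s)<1$.
\end{proposition}

\begin{proof}
Let $\frac12\le\re(s_0)<1$. By Proposition~\ref{prop-local}, there are factorizable $\mathbf K$-finite vectors $f=\otimes f_v$ and $f'=\otimes f'_v$, spherical at almost all places, such that
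$$
m(s)=\prod_v\langle\cN_v(s)f_v,f'_v\rangle
$$
has order at most $0$ at $s_0$. Almost all factors of this product equal $1$. By Proposition~\ref{prop-scalar},
$$
\langle\cR(s)f,f'\rangle=L(s,\sigma,r\otimes\chi)\,d(s)\,m(s),
$$
and $d(s)$ also has order at most $0$ at $s_0$. The left side is holomorphic at $s_0$, by Lemma~\ref{lem-stabilizer} and Theorem~\ref{thm-global}. Hence $L(s,\sigma,r\otimes\chi)$ is holomorphic at $s_0$.

By \eqref{eq-quotient} and (RS), we have a functional equation
\begin{equation}\label{eq-FE}
L(s,\sigma,r\otimes\chi)=\varepsilon(s)\,L(1-s,\sigma^\vee,r\otimes\chi^{-1}),
\end{equation}
where $\varepsilon(s)$ is a non-zero constant times an exponential. Passing to $(\sigma^\vee,\chi^{-1})$ replaces $\tau$ by $\tau^\vee$, so this pair also satisfies the hypothesis. This gives holomorphy for $0<\re(s)\le\frac12$.
\end{proof}

If $\tau\cong\tau^\vee$, then $\sigma\cong\sigma^\vee\otimes\omega^2\chi^2$. The next proposition therefore covers the remaining pairs.

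\begin{proposition}\label{prop-selfdual}
If $\sigma\cong\sigma^\vee\otimes\eta$ for a Hecke character $\eta$, then $L(s,\sigma,r\otimes\chi)$ is holomorphic for $0<\re(s)<1$.
\end{proposition}

\begin{proof}
The function
$$
L^S(s,\sigma\times(\sigma\otimes\eta^{-1}))=L^S(s,\wedge^2\sigma\otimes\eta^{-1})\,L^S(s,\sigma,\Sym^2\otimes\eta^{-1})
$$
has a pole at $s=1$. So one of the two factors on the right has a pole there.

Case I: the first factor has a pole. Then $\eta$ is an isobaric summand of $\wedge^2\sigma$. Since $\wedge^2\sigma\cong(\wedge^2\sigma)^\vee\otimes\omega$, so is $\omega\eta^{-1}$. Write $\wedge^2\sigma=\omega\eta^{-1}\boxplus\Pi$. We have $\sigma\otimes\chi\omega\eta^{-1}\cong\tau$, so \eqref{eq-quotient} becomes
$$
L(s,\sigma,r\otimes\chi)=L(s,(\sigma\otimes\chi)\times\Pi).
$$
The claim follows from (RS).

Case II: the second factor has a pole. We apply (D). If $\sigma=\pi_1\boxtimes\pi_2$, let $E=F$. In the Asai case, let $E$ be the quadratic extension and let $\pi_2$ be the Galois conjugate of $\pi_1$. We may take $\pi_1$ and $\pi_2$ unitary. Let $\omega_1$ and $\omega_2$ be their central characters. A subscript $E$ denotes base change. Put
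$$
\Sigma_1=\Sym^2\pi_1\otimes\omega_2,\qquad\Sigma_2=\Sym^2\pi_2\otimes\omega_1 .
$$
By (T) and a comparison of Satake parameters,
$$
\sigma_E\cong\pi_1\boxtimes\pi_2,\qquad\tau_E\cong(\pi_1\boxtimes\pi_2)\otimes\omega_1\omega_2\chi_E .
$$
In the same way, $\wedge^2\sigma$ is $\Sigma_1\boxplus\Sigma_2$ if $E=F$, and it is the automorphic induction of $\Sigma_1$ if $E\neq F$.

For a two-dimensional representation $\phi$ we have $\phi\otimes\Sym^2\phi=\Sym^3\phi\oplus(\phi\otimes\det\phi)$. By (T), this gives an identity of complete $L$-functions over $E$:
$$
L(s,(\sigma_E\otimes\chi_E)\times\Sigma_1)=C(s)\,L(s,\tau_E),\qquad C(s)=L(s,\Sym^3\pi_1\times(\pi_2\otimes\omega_2\chi_E)).
$$
Let $\eta_{E/F}$ be the quadratic character of $E/F$ when $E\neq F$. Then \eqref{eq-quotient} becomes
$$
L(s,\sigma,r\otimes\chi)=
\begin{cases}
C(s)\,L(s,(\sigma\otimes\chi)\times\Sigma_2)&\text{if }E=F,\\
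C(s)\,L(s,\tau\otimes\eta_{E/F})&\text{if }E\ne F .
\end{cases}
$$
In both cases the claim follows from (RS).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Propositions~\ref{prop-general} and~\ref{prop-selfdual} prove Conjecture~\ref{conj}. Outside the strip $0<\re(s)<1$, the function $L(s,\tau)$ is finite and non-zero. So by \eqref{eq-quotient}, $L(s,\sigma,r\otimes\chi)$ has the same poles as $B(s)$, with the same orders. The representation $\wedge^2\sigma$ of $\GL_6(\A)$ has at most one cuspidal summand on $\GL_4(\A)$. The description of the poles now follows from (RS).

In case (ii) our $L$-function is entire. It has finite order, being a quotient of functions of finite order. It is bounded on vertical lines far to the right, by the Euler product and Stirling's formula. By \eqref{eq-FE} it is also bounded on vertical lines far to the left. The Phragm\'en--Lindel\"of principle shows that it is bounded in vertical strips.
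\end{proof}

\subsection{Proofs of Corollaries~\ref{cor-zeros} and~\ref{cor-sums}}

\begin{proof}[Proof of Corollary~\ref{cor-zeros}]
We have $\wedge^2\sigma^\vee\otimes\omega\cong\wedge^2\sigma$. So \eqref{eq-quotient} for the pair $(\sigma^\vee,\omega)$ reads
$$
L(s,\sigma^\vee\times\wedge^2\sigma)=L(s,\sigma)\,L(s,\sigma^\vee,r\otimes\omega).
$$
The last factor is holomorphic at $s_0$ by Theorem~\ref{thm-main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-sums}]
The reciprocals of the archimedean factors are entire of finite order. Hence so is $D(s)=\sum a_nn^{-s}$. By \eqref{eq-FE}, Stirling's formula and the Phragm\'en--Lindel\"of principle, $D(s)$ has polynomial growth in vertical strips.

The Mellin transform $\tilde h$ of $h$ is entire and decreases rapidly in vertical strips. For large $c$ we have
$$
\sum_na_nh(n/X)=\frac1{2\pi i}\int_{\re s=c}D(s)\tilde h(s)X^s\,ds .
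$$
Moving the contour to $\re(s)=-C$ gives the bound.
\end{proof}

\end{document}
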